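# Every compact 4-manifold contains infinitely many exotically knotted surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact smooth 4-manifold contains, in every sufficiently large genus, infinitely many closed connected orientable surfaces that are topologically isotopic but pairwise smoothly inequivalent. There is no hypothesis on orientability, boundary, fundamental group or gauge-theoretic invariants. The surfaces are distinguished by the simply connected 4-manifolds that embed in their irregular branched covers.

## 1. Introduction

**Theorem A.** *Let $Z$ be a compact connected smooth 4-manifold, possibly non-orientable and possibly with boundary. There is $g_0=g_0(Z)$ such that, for every $g\ge g_0$, the interior of $Z$ contains infinitely many closed, connected, oriented, null-homologous smooth surfaces of genus $g$ with the following properties.*

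1. *Any two are related by a topological ambient isotopy supported in one fixed 4-ball.*
2. *No diffeomorphism of $Z$ carries one of them to another.*

The diffeomorphisms in (2) need not preserve any orientation or fix the boundary.

**Previous results.** Yasui [Y] proved that every 4-manifold contains exotically knotted submanifolds of codimension 0 and of codimension 1. He observed, after his Question 1.18, that the corresponding statement for surfaces was unknown. Theorem A proves it.

As far as I know, all earlier exotic surfaces lie in special ambient manifolds.

- Closed orientable examples were found in manifolds with nonvanishing Seiberg–Witten invariants [FS1, HS], and in certain connected sums [AKMR].
- Non-orientable examples in $S^4$ go back to Finashin, Kreck and Viro [FKV], and include Miyazawa's projective planes [Mi].
- Orientable examples with boundary in $B^4$ appear in [Ha, JMZ].
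- The closed orientable case in $S^4$ was still listed as open in March 2026 [N]. A smoothly knotted 2-sphere with infinite cyclic group, which would give an exotic pair in $S^4$, has since been announced [O]. I know that work only through citations, and nothing here depends on it.

No fixed pair in $S^4$ can yield Theorem A, since an exotic pair in a ball becomes smoothly isotopic in $\#^k(S^2\times S^2)$ for large $k$ [Ga]. The surfaces must interact with the topology of $Z$.

Our bound $g_0$ depends on $Z$, so the stronger form of Yasui's question, asking for one surface type that works in all $Z$, remains open. Our surfaces are topologically knotted, so we make no claim about unknotted surfaces.

**Method.** We put Gompf's infinite order cork in a ball in $Z$. Twisting it gives homeomorphisms of $Z$ that are topologically isotopic to the identity. This device is taken from [Y, §10]. The problem is to find a surface that remembers the twist.

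Sections 3 and 4 introduce a class of 4-manifolds in which the twist can be detected. The class is closed under connected sums and under sufficiently generic surgeries on circles, although these operations destroy Seiberg–Witten invariants. Section 5 constructs a branched cover of $Z$ in this class, with singular branch set. Section 6 makes the branch set a smooth connected oriented surface without leaving the class.

The use of infinite covers to detect exotic structures is inspired by [G3, DHHRS]. The use of extra trivial branch spheres to remove singularities is inspired by [IP].

## 2. Preliminaries

Manifolds are smooth. In dimensions at most four we pass freely between the smooth and PL categories. Codimension-zero embeddings of oriented manifolds preserve orientation and land in the interior. We write $\nu$ for an open tubular neighbourhood. Two standard facts are used repeatedly.

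**(F1)** In a 4-manifold, homotopic embeddings of a compact 1-manifold (rel endpoints) are ambient isotopic.

**(F2)** Suppose an orientation-preserving circle $\gamma$ meets an embedded 3-sphere $\Theta$ transversely in one point. Then surgery on $\gamma$, with either framing, has the same result as cutting along $\Theta$ and capping with two balls. The identification is the identity outside a neighbourhood of $\Theta\cup\gamma$. Indeed, that neighbourhood is a punctured $S^1\times S^3$, and both operations turn it into a ball.

Over a smooth point of the branch set, the branched covers we construct are locally diffeomorphisms or have the form $(z,w)\mapsto(z^2,w)$. A cover is *simple* if each meridian has monodromy a transposition. Total spaces will always be oriented. A local orientation of the base then gives each sheet a *sign*.

### The cork

Let $(C,f)$ be Gompf's contractible cork $C(1,1;-1)$. If $X$ contains specified disjoint copies of $C$, let $X[m]$ be the result of regluing all of them by $f^m$. By Freedman [Fr], there is a homeomorphism $X\to X[m]$ that is the identity outside the corks. We need two further results.

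**(C1)** [G2, §2] Let $T$ be a regular fibre of an elliptic surface $E(n)$. The cork embeds in the union of a neighbourhood of $T$ and three 2-handles attached along vanishing cycles. Inside this union, regluing by $f^m$ is Fintushel–Stern knot surgery on $T$ with the twist knot $K_m$. Its Alexander polynomial is
$$\Delta_m(t)=-mt+(2m+1)-mt^{-1}.$$

**(C2)** [NS] Every twisted double $C\cup_{f^m}\overline C$ is diffeomorphic to $S^4$.

Removing an open ball from the second half of $C\cup_{\rm id}\overline C$ gives a 4-ball $D\supset C$. By (C2) and Cerf's theorem, $D[m]\cong D$ rel boundary. Fix an embedding $D\subset\operatorname{int}Z$. For a cover of $Z$ that is unbranched over $C$, the notation $X[m]$ refers to all lifts of $C$.

### Model manifolds

Write the K3 surface as the fibre sum of two copies of $E(1)$; see [GS]. Let $A\subset K3$ be the union of the first copy of $E(1)\setminus\nu(\text{fibre})$ and a closed neighbourhood of a section. Then $A$ is compact and simply connected, with connected boundary. It contains $C$ and a cusp neighbourhood of $T$, and the section is a sphere in $A$ meeting $T$ once. By (C1), $A[m]$ is the knot surgery of $A$ along $T$.

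The neck of the fibre sum contains a Lagrangian rim torus $L$ disjoint from $A$. It has a dual sphere, so $K3\setminus L$ is simply connected. After perturbing the symplectic form, $L$ is symplectic [G1, Lemma 1.6]. Form the following fibre sums along tori $L\times\{\mathrm{pt}\}$:

- $Q$ is $L\times T^2$ summed with one copy of $K3$;
- $Y_r$ is $L\times S^2$ summed with $r\ge1$ copies of $K3$;
- $Y_r^\circ$ is $L\times D^2$ summed with $r\geq 1$ copies of $K3$.

Each $K3$ contributes one copy of $A\supset C$. The manifold $Y_r$ is closed, simply connected and symplectic [G1], with $b_2^+>1$.

## 3. Detecting the twist

A *test manifold* is a compact, oriented, simply connected 4-manifold with connected nonempty boundary. Each $A[n]$ is one.

**Lemma 3.1.** *If a test manifold $P$ embeds in $X$, then it embeds in the complement of any properly embedded 1-manifold $\Gamma\subset\operatorname{int}X$. In particular, it still embeds after connected sums and surgeries on circles.*

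*Proof.* Make $\partial P$ transverse to $\Gamma$. Since $P$ is simply connected and $\partial P$ is connected, the arcs and circles of $\Gamma\cap P$ can be homotoped rel endpoints into a collar of $\partial P$. By (F1), the complement of this collar, which is a copy of $P$, can be isotoped off $\Gamma$. ∎

Let $\mathcal M$ be a collection of connected oriented 4-manifolds. An *$\mathcal M$-sum* is a finite connected sum of members of $\mathcal M$, with repetitions allowed. For a connected oriented $X$, write $X\prec\mathcal M$ if $X$ has a connected covering space in which every compact subset of the interior has a neighbourhood that embeds in an $\mathcal M$-sum.

**Lemma 3.2.** *Suppose $X\prec\mathcal N$ for every $X\in\mathcal M$. Then every test manifold that embeds in an $\mathcal M$-sum also embeds in an $\mathcal N$-sum.*

*Proof.* Let $P\subset X_1\#\cdots\#X_k$, and let $\widehat X_i$ be the covers in the definition. The connected sum has a cover that is a connected sum of copies of the $\widehat X_i$, arranged along a possibly infinite tree. Since $P$ is simply connected, its embedding lifts to this cover.

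By compactness, the lift lies in a finite connected sum of relatively compact connected open subsets of these copies. Each of these subsets embeds in an $\mathcal N$-sum, and hence so does their connected sum. ∎

For an integer $m$, define
$$\mathcal C_m^0=\{S^4,\,Q[m]\},\qquad \mathcal C_m^{k+1}=\{X: X\prec\mathcal C_m^k\},\qquad \mathcal C_m=\bigcup_k\mathcal C_m^k .$$
This is an increasing union. If $\mathcal M\subset\mathcal C_m$ is finite and $X\prec\mathcal M$, then $X\in\mathcal C_m$. In particular, $\mathcal C_m$ contains $S^1\times S^3$ and is closed under connected sum.

**Proposition 3.3.** *Let $m$ and $n$ be primes. If $A[n]$ embeds in a member of $\mathcal C_m$, then $n=m$.*

*Proof.* Consider the cover of $Q[m]$ induced by $\mathbb R^2\to T^2$. Each compact subset of it lies in some $Y_r^\circ[m]$. Repeated use of Lemma 3.2 therefore embeds $A[n]$ in
$$Y_{r_1}^\circ[m]\#\cdots\#Y_{r_l}^\circ[m].$$

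Every summand here has nonempty boundary. For each connected sum sphere, remove an arc that crosses it once and joins the boundaries of the two adjacent summands. The interior of what remains is that of the boundary connected sum. By Lemma 3.1, $A[n]$ embeds there.

Put $r=\sum r_i$. The manifolds $Y_{r_i}^\circ[m]$ embed disjointly in $Y=Y_r[m]$ with connected complement, so their boundary connected sum also embeds in $Y$. Thus $A[n]\subset Y$.

Replace this copy of $A[n]$ by $A$, and call the result $Y'$. It is homeomorphic to $Y$. The torus $T\subset Y'$ lies in a cusp neighbourhood, is homologically essential, and has simply connected complement. Knot surgery on it with $K_n$ gives $Y$. Applying the knot surgery formula [FS2] to the two descriptions of $Y$ gives
$$\mathcal{SW}_{Y'}\cdot\Delta_n(t)=\pm\,\mathcal{SW}_{Y_r}\cdot\prod_{i=1}^r\Delta_m(t_i)$$
in the group ring of the free abelian group $H_2(Y)$. Here $t$ and the $t_i$ are the nontrivial group elements given by twice the classes of the tori.

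Choose a translation-invariant total order on $H_2(Y)\cong H_2(Y_r)$ that refines pairing with the symplectic class of $Y_r$. By Taubes [T], that pairing has a unique maximum among the basic classes of $Y_r$, and the invariant there is $\pm1$. Leading coefficients are multiplicative. The right side has leading coefficient $\pm m^r$, and the leading coefficient of the left side is divisible by $n$. Hence $n=m$. ∎

## 4. Three constructions within $\mathcal C_m$

### Hyperbolization

Let $X$ be a compact connected oriented 4-manifold. Triangulate it, cone off each boundary component, and apply Gromov's hyperbolization [DJ, §§1 and 4c; CD, §7]. The result is a finite connected nonpositively curved cube complex $G$ with these properties.

- Each cone point survives as a vertex whose link is the corresponding component of $\partial X$. All other vertex links are PL 3-spheres.
- Removing small open cone neighbourhoods of the cone points leaves an oriented manifold $H(X)$ with boundary $\partial X$.
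- There is a degree-one map $H(X)\to X$ that is the identity on the boundary. (The hyperbolization map respects simplices. It can be given this form simplex by simplex, since truncated simplices are contractible.)
- If $X$ is closed, $H(X)$ is oriented cobordant to $X$.

**Lemma 4.1.** *$H(X)\in\mathcal C_m$ for every $m$.*

*Proof.* First let $E$ be a closed connected oriented 3-manifold. By geometrization, each prime summand has universal cover $S^3$, $S^2\times\mathbb R$ or $\mathbb R^3$. So compact subsets of the universal cover of $E$ embed in $S^3$, and $E\times I\prec\{S^4\}$.

The universal cover $\widetilde G$ is a CAT(0) cube complex. For a vertex $v$, let $J_v$ be the union of the half-size corner subcubes at $v$. It is a cone on the link of $v$. Its boundary is tiled by 3-cells dual to the edges at $v$.

Enumerate the vertices in order of nondecreasing edge distance from a base vertex. At any other vertex $v$, the *descending* edges, those leading closer to the base vertex, span a cube. Suppose $u$ precedes $v$ and $J_u\cap J_v\neq\emptyset$. Then $u$ and $v$ are opposite corners of a cube, and this cube has a descending edge at $v$.

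It follows that $J_v$ meets the union of the earlier pieces exactly in the union of the 3-cells dual to the descending edges. This is a regular neighbourhood of a simplex in the link of $v$, so it is a 3-ball.

Remove from $\widetilde G$ the lifted neighbourhoods of the cone points. We obtain a cover of $H(X)$ exhausted by boundary connected sums of 4-balls and manifolds $E\times I$, with $E$ a component of $\partial X$. The interior of a boundary connected sum embeds in the corresponding connected sum. The lemma follows. ∎

### Gluing two copies along circles

**Lemma 4.2.** *Let $M=M_0\#(S^1\times S^3)$ with $M_0\in\mathcal C_m$. Let $\gamma=\gamma_0\sqcup\dots\sqcup\gamma_l$ be framed circles, each with intersection number one with $\{\mathrm{pt}\}\times S^3$. Glue two identically oriented copies of $M\setminus\nu\gamma$ along each new boundary component $S^1\times S^2$ by $(\theta,v)\mapsto(-\theta,v)$. The result belongs to $\mathcal C_m$.*

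*Proof.* Let $\widehat M$ be the infinite cyclic cover dual to $\{\mathrm{pt}\}\times S^3$. It is an infinite chain of copies of $M_0$, and the preimage of each $\gamma_i$ is a single line. The glued manifold is covered by two copies of $\widehat M\setminus\nu(\text{lines})$, glued along each $\mathbb R\times S^2$ by $(s,v)\mapsto(-s,v)$.

Removing a tube around a line gives the same manifold as removing an open 4-ball centred on the line together with the rest of the line. Under this identification, $\mathbb R\times S^2$ becomes $S^3$ minus its poles, and the gluing map becomes the reflection exchanging the poles.

Our cover is therefore an open subset of $\widehat M\#\widehat M\#l(S^1\times S^3)$. Its compact subsets embed in $\{M_0,S^1\times S^3\}$-sums. ∎

### Small cancellation surgery

Consider a finite presentation with cyclically reduced relators. A *piece* is a word that occurs in two different positions among the cyclic relators and their inverses. The presentation is $C(6)$ if no cyclic relator is a product of fewer than six pieces.

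A $C(6)$ presentation without proper powers is diagrammatically reducible [Ge]. By Corson and Trace [CT], every finite subcomplex of the universal cover of its presentation complex then collapses to a graph. In particular, any such subcomplex containing a 2-cell has a *free edge*, meaning an edge traversed exactly once in total by its 2-cells.

**Lemma 4.3.** *Let $X$ be an oriented 4-manifold containing finitely many disjoint cooriented 3-spheres $\Theta_e$ with connected complement. Suppose that cutting along them and capping gives $X_0\in\mathcal C_m$. Let $\gamma_s$ be finitely many disjoint framed circles transverse to the spheres, and let $R_s$ be the cyclic word recording the crossings of $\gamma_s$.*

*If $\langle\, \{e\}\mid \{R_s\}\,\rangle$ is $C(6)$ without proper powers, then surgery on all the $\gamma_s$ gives a member of $\mathcal C_m$.*

*Proof.* Recording crossings gives a surjection from $\pi_1(X)$ to the presented group. Let $\widetilde K$ be the universal cover of the presentation complex. The corresponding cover of $X$ has a punctured copy of $X_0$ for each vertex of $\widetilde K$, a lifted sphere for each edge, and a closed lift of some $\gamma_s$ for each 2-cell. Surgery on all these lifts gives a cover of the surgered manifold.

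For a finite connected subcomplex $\Lambda\subset\widetilde K$, build a manifold $X_\Lambda$ as follows. Take a copy of $X_0$ for each vertex, form a connected sum for each edge, and surger the circle of each 2-cell. Every compact subset of our cover has a neighbourhood that embeds in some $X_\Lambda$.

If $\Lambda$ has a 2-cell, choose a free edge. Its sphere meets one surgery circle once and misses the others. By (F2), deleting that edge and 2-cell does not change $X_\Lambda$. By induction we may assume that $\Lambda$ is a graph. Then $X_\Lambda$ is an $\{X_0,S^1\times S^3\}$-sum. ∎

## 5. A cover with singular branch set

We first use a branched cover to stabilize $Z$. Let $\widetilde Z$ be $Z$ if $Z$ is orientable, and its orientation double cover otherwise.

**Lemma 5.1.** *For every $k\ge0$ there is a simple branched cover*
$$p:N_k=\widetilde Z\#\widetilde Z\#\widetilde Z\#(S^2\widetilde\times S^2)\#k(S^2\times S^2)\longrightarrow Z$$
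*whose branch set is a connected orientable surface $B$ lying in a ball disjoint from $D$.*

*Proof.* Start with the threefold cover of $S^4$ branched along a trivial link of two spheres, with monodromies $(12)$ and $(23)$. Its total space is $S^4$. The monodromy group is $S_3$, so we can join the spheres by an arc along which the two meridians have the same monodromy.

Over a ball neighbourhood of this arc, the cover consists of a trivial sheet and a copy of $S^1\times B^3$. The latter has deck involution $(\theta,v)\mapsto(-\theta,\rho v)$, where $\rho$ is a reflection. The boundary involution extends over $D^2\times S^2$ as $(z,v)\mapsto(\bar z,\rho v)$, with quotient a 4-ball and branch set an annulus. It also commutes with the Gluck twist of $S^1\times S^2$ about an axis in the mirror plane of $\rho$.

Both surgeries on the core circle are therefore simple covers of $S^4$ branched along a sphere. One of them is $S^2\widetilde\times S^2$. Adding $k$ trivial handles to the branch sphere adds $k$ summands $S^2\times S^2$.

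Finally, take three copies of $\widetilde Z\to Z$ and a ball disjoint from $D$. Over this ball choose one sheet from each copy, all of the same sign. Replace these sheets by the cover just constructed, punctured away from its branch set. ∎

Choose a lift $D_1\supset C_1$ of $D\supset C$. Orient $N_k$ so that $C_1$ has the same orientation as $C\subset Q$.

**Proposition 5.2.** *There are $k$, a manifold*
$$M=M_0\#(S^1\times S^3),\qquad M_0=Q\#H(N_0)\#(\text{copies of }H(\mathbb{CP}^2)\text{ or }H(\overline{\mathbb{CP}^2})),$$
*framed circles $\gamma\subset M\setminus C$ as in Lemma 4.2, and a diffeomorphism from the surgery of $M$ along $\gamma$ to $N_k$ that restricts to the identification $C=C_1$.*

*Proof.* We use Kreck's theorem [K, Theorem 2] in the following form. Let $V'$ and $W$ be compact connected oriented 4-manifolds with the same boundary and with non-spin universal covers. Suppose they have maps to $B\pi$ that agree on the boundary and induce isomorphisms on $\pi_1$. If $V'\cup\overline W$ vanishes in
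$$\Omega_4^{SO}(B\pi)\cong\mathbb Z\oplus H_4(\pi),$$
then the identity of the boundary extends to a diffeomorphism after adding copies of $S^2\times S^2$ to each side.

Choose the last summands of $M_0$ so that $\sigma(M_0)=\sigma(N_0)$. Put
$$W=N_0\setminus\operatorname{int}C_1,\qquad V=M_0\setminus\operatorname{int}C,\qquad \pi=\pi_1(N_0).$$
Since $D\setminus\operatorname{int}C$ is simply connected, $\pi_1(W)=\pi$. The summand $S^2\widetilde\times S^2$ makes the universal cover of $W$ non-spin.

Map $W$ to $N_0$ by collapsing its part in $D_1$ to a point. Map $V$ to $N_0$ by collapsing all summands except $H(N_0)$ and applying the degree-one map. We may arrange that these maps agree on $\partial V=\partial W$. The fundamental class of $V\cup\overline W$ maps to zero in $H_4(N_0)$: if $N_0$ is closed the two degrees cancel, and otherwise the group is zero. The signature also vanishes, so $V\cup\overline W$ is null-bordant over $B\pi$.

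A degree-one map is surjective on fundamental groups, so $\pi_1(V)\to\pi$ is onto. Its kernel is finitely normally generated. Surger circles that normally generate it, and one trivial circle with the twisted framing. This produces $V'$ satisfying Kreck's hypotheses.

Stabilization is also surgery on a circle. Hence, for some $k$, the pair $(N_k,C_1)$ is obtained from $(M_0,C)$ by surgery on circles $\gamma_1,\dots,\gamma_l$ outside $C$.

Now regard $M_0$ as the surgery of $M$ along $\gamma_0=S^1\times\{\mathrm{pt}\}$. Band each $\gamma_i$, $i\geq1$, with a parallel copy of $\gamma_0$. These copies are null-homotopic after the surgery on $\gamma_0$. By (F1) the new link is isotopic to the old one in $M_0\setminus C$, and we transport the framings. Each circle now has intersection number one with $\{\mathrm{pt}\}\times S^3$. ∎

Let $S\subset N_k\setminus C_1$ be the link of belt spheres of these surgeries. Isotope it off the lifts of $D$ other than $D_1$. By (C2), twisting inside those other balls has no effect. Thus
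$$(N_k\setminus\nu S)[m]\cong M[m]\setminus\nu\gamma$$
compatibly with the product coordinates on the boundary components $S^1\times S^2$.

Let $F=S_+\cup S_-$ be the oriented boundary of a thin product $S\times[-\varepsilon,\varepsilon]\subset\nu S$. Let $X_1\to N_k$ be the double cover branched along $F$, obtained by cutting along this product. It is trivial outside $\nu S$, and over each $S^2\times D^2$ it is $S^2\times(\text{annulus})$.

Therefore $X_1[m]$ is the manifold of Lemma 4.2 associated with $M[m]$. By Lemmas 4.1, 4.2 and 3.1,
$$X_1[m]\in\mathcal C_m\quad\text{and}\quad A[m]\text{ embeds in }X_1[m],\qquad\text{for every }m.\tag{1}$$

The composite $q:X_1\to N_k\to Z$ has branch set $B\cup p(F)$, which is disjoint from $C$. If $Z$ is orientable, there are six sheets, all of the same sign. Otherwise there are six of each sign.

## 6. Making the branch set smooth and connected

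**Proposition 6.1.** *For every sufficiently large $g$, there is a closed connected oriented null-homologous surface $\Sigma\subset\operatorname{int}Z\setminus C$ of genus $g$, and a connected oriented finite cover $X\to Z$ branched along $\Sigma$, such that for every $m$*
$$X[m]\in\mathcal C_m\quad\text{and}\quad A[m]\text{ embeds in }X[m].$$

We will temporarily change the base by the following operation. Suppose the branches of the branch set are oriented. Call two points of it *opposite* if there is a diffeomorphism $U_1\to U_2$ between small disjoint ball neighbourhoods of them that

- matches the branch sets and reverses the orientation of every branch, and
- lifts to an orientation-reversing diffeomorphism $q^{-1}(U_1)\to q^{-1}(U_2)$.

In all our local models, $q^{-1}(U_i)$ is a disjoint union of balls. The *self-sum* at these points removes the interiors of the balls and glues their boundaries, both upstairs and downstairs.

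A self-sum creates a 3-sphere in the base, which we call a *base neck*. The total space stays oriented and gains summands $S^1\times S^3$. The branch set stays oriented and loses the two points. Every operation below takes place away from $C$, its lifts, and the existing base necks.

### Step 1. Pair off the singular points

Orient $B$, and let $R\subset N_k$ be the ramification surface of $p$. Isotope $S$ to be transverse to $R$, so that near each intersection point there are coordinates in which
$$p(z,w)=(z^2,w),\qquad S=\{w=z\}.$$
Then $p|_S$ is an immersion. By general position, the singular points of $B\cup p(S)$ are of three kinds, each involving exactly two branches:

- (a) transverse double points of $p(S)$;
- (b) transverse intersections of $p(S)$ with $B$, where $S$ lies on an unramified sheet;
- (c) the images of the points of $S\cap R$.

For small $\varepsilon$, all singular points of $B\cup p(F)$ lie in clusters near these points. The two parallel copies $S_\pm$ are oppositely oriented. So a point of kind (a) gives four nodes, two of each sign, and a point of kind (b) gives two nodes of opposite signs. Signs refer to a local orientation of $Z$.

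Near a point of kind (c) we may assume $S_\pm=\{w=z\pm\varepsilon\}$. Isotope $S_-$ to the graph
$$w=\varphi(z)-\varepsilon,\qquad \varphi(x+iy)=\lambda(|z|)\,x+iy.$$
Here $\lambda$ is nondecreasing, equals $-1$ near $0$, equals $1$ on $[\varepsilon/2,\infty)$, and has a single zero $r_0$, with $\lambda'(r_0)>0$. The linear isotopy misses $S_+$. This cluster now has exactly four singular points.

*Two tangencies with $B$.* These are at $(0,\pm\varepsilon)$. Near their preimages, $F$ is $\{w=\varepsilon+z\}$ and $\{w=-\varepsilon-\bar z\}$ respectively. The map $(z,w)\mapsto(z,-\bar w)$ commutes with $p$ and matches these two germs. It reverses the orientations of $N_k$, $B$ and $F$. It lifts to the double cover $X_1$, and to the remaining trivial sheets. So the tangencies are opposite.

*A node of $p(S_+)$ with $p(S_-)$.* This is the solution $z=\varepsilon$ of $z+\varphi(z)=2\varepsilon$. Both branches are holomorphic there, and exactly one has the complex orientation. The node is negative.

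*A self-intersection of $p(S_-)$.* Since $\varphi$ is odd, this comes from its nonzero zeros $z=\pm r_0$. The two branches are graphs over the coordinate $z^2$, with difference $\pm2\varphi$. The Jacobian of $\varphi$ there is $r_0\lambda'(r_0)>0$. The node is positive.

In every cluster, therefore, the nodes can be grouped into pairs of opposite sign. We check that each such pair is opposite.

At both nodes choose coordinates compatible with the local orientation of $Z$, in which the branches are the axes and $\{z=0\}$ has the complex orientation. In case (a), take $\{z=0\}$ from the same sheet of $p$ at both nodes. In case (b), take it to be $B$. The orientations of $\{w=0\}$ then differ, so $(z,w)\mapsto(z,\bar w)$ reverses both branches.

This map lifts to an orientation-reversing map of the sheets of $p$ that matches the branches of $F$. In case (c), this uses the fact that the two sheets involved have the same sign. It then lifts to $X_1$.

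Perform the self-sums at all these pairs. The branch set becomes a smooth oriented surface $B'\sqcup F'$. Meridians of $F'$ have monodromy a transposition. Meridians of $B'$ have monodromy a product of two disjoint transpositions.

### Step 2. Make the cover simple

The normal bundle of $B'$ is oriented, using the orientation of $B'$ and that of the ramified sheets. Its Euler number is zero, because $B$ lies in a ball and self-sums at smooth points of $B$ preserve the Euler number. Fix a tubular neighbourhood $B'\times D^2$.

The ramification surface over $B'$ is an unbranched double cover $R'\to B'$. The map $H^1(B';\mathbb Z)\to H^1(B';\mathbb Z/2)$ is onto, so
$$R'=\{(b,\zeta)\in B'\times S^1:\zeta^2=h(b)\}$$
for some smooth $h:B'\to S^1$. The ramified part of $q$ over $B'\times D^2$ is a double cover of $R'\times D^2$ branched along $R'\times0$, followed by the projection to $B'\times D^2$.

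Choose a diffeomorphism $\psi$ of $D^2$ that is the identity near the boundary and has $\psi(0)=1/2$. Replace the projection by
$$(b,\zeta,u)\longmapsto\big(b,\ \zeta\,\psi(\zeta^{-1}u)\big).$$
The total space is unchanged. The surface $B'$ is replaced by the embedded oriented surface $\{(b,\zeta/2)\}\cong R'$, and the cover is now simple.

### Step 3. Add trivial spheres

Choose a ball $U$ disjoint from the branch surface, with a base point $*$, and number the sheets over it. Let $i$ and $j$ be sheets of the same sign.

To *insert a sphere of type $(ij)$*, choose a 3-ball $\Delta$ inside a small 4-ball $U_\Delta\subset U\setminus\{*\}$. Cut sheets $i$ and $j$ along $\Delta$ and reglue them crosswise. This adds $\partial\Delta$ to the branch surface. It replaces two lifts of $U_\Delta$ by $S^3\times I$, so the total space gains a summand $S^1\times S^3$.

For each sheet $i$, choose two other sheets $i'\ne i''$ of the same sign. In disjoint balls, insert

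- one *auxiliary* sphere for each pair of sheets of the same sign;
- for each $i$, four *marked* spheres, two of type $(ii')$ and two of type $(ii'')$.

For a marked sphere belonging to $i$, call the lift of $\partial U_\Delta$ to sheet $i$ a *marked neck*. Coorient it inward. Name the marked necks $x_i,x_i'$ for type $(ii')$, and $y_i,y_i'$ for type $(ii'')$. Cutting and capping all marked necks leaves the connected sum of $X_1$ with copies of $S^1\times S^3$.

**Lemma 6.2.** *Let $(x,y)$ be $(x_i,y_i)$ or $(x_i',y_i')$. Let $w(x,y)$ be a word with exponent sum zero in each letter. There is a loop at $*$ in $U$, avoiding the branch surface and with trivial monodromy, such that:*

- *its lift to sheet $i$ is based homotopic to a loop whose crossings with the marked necks spell exactly $w$;*
- *all its other lifts are null-homotopic.*

*The homotopies lie over $U$.*

*Proof.* Let $\alpha$ be a meridian of the marked sphere for $x$, followed by a meridian of the auxiliary sphere of type $(ii')$. Its monodromy is trivial. Its lift to sheet $i$ crosses $x$ once and crosses no other marked neck. Its lifts to sheets other than $i,i'$ are null-homotopic, because the meridian discs lift to those sheets.

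Define $\beta$ in the same way from $y$ and $(ii'')$, and take the loop $w(\alpha,\beta)$. On every sheet other than $i$, at least one of $\alpha,\beta$ lifts to the trivial element. Since $w$ has zero exponent sums, $w(\alpha,\beta)$ also lifts trivially there. ∎

### Step 4. Connect the surface

Any two points of the branch surface are now opposite. To see this, choose coordinates at each point in which the surface is $\{z=0\}$ with the complex orientation and the ramified sheets are positive. The numbers of unramified sheets of each sign agree at the two points. So $(z,w)\mapsto(z,\bar w)$ has the required lift.

Fix a component of the branch surface that existed before Step 3. Join every other component to it by one self-sum. We obtain a connected oriented surface, of some genus $g_0$. Further self-sums outside $U$ raise the genus by one each, so we can reach any $g\ge g_0$. We choose all the balls to miss the loops and meridian discs in Lemma 6.2, so that lemma remains valid.

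Call the result $X_2\to Z^+$, with branch surface $\Sigma$. Cutting and capping the marked necks of $X_2[m]$ gives $X_1[m]$ summed with copies of $S^1\times S^3$. By (1), this manifold belongs to $\mathcal C_m$.

### Step 5. Restore the base

Number the base necks. For the $j$-th one, choose a loop $\ell_j$ at $*$ in $Z^+\setminus(\Sigma\cup C)$ that crosses it once and misses the others. We can also arrange three further properties.

1. *The loop preserves orientation.* If $Z$ is orientable, then so is $Z^+$. Otherwise, compose with an orientation-reversing loop of $Z$ if necessary.
2. *It crosses the boundaries of the marked balls $U_\Delta$ at most once in total.* This is possible because each self-sum has at most one foot in such a ball.
3. *Its monodromy is trivial.* By (1) of this list, the monodromy preserves the signs of the sheets. It can therefore be cancelled by meridians of auxiliary spheres.

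The lift of $\ell_j$ starting on sheet $i$ thus spells a word of length at most one in the marked necks. Enumerate the pairs $(i,j)$ by $s=1,2,\dots$, and call this word $e_s$. Let $(x,y)$ be one of the pairs $(x_i,y_i)$, $(x_i',y_i')$ that does not involve the letter of $e_s$. Put
$$w_s=\prod_{a=6s+1}^{6s+6}x^ay^ax^{-a}y^{-a},\qquad R_s=e_sw_s .$$

Each $R_s$ is cyclically reduced and has at least 24 syllables, where a syllable is a maximal power of one letter. The exponents and their signs show that no ordered pair of consecutive syllables occurs twice among the cyclic words $R_s^{\pm1}$. So no $R_s$ is a proper power, and a piece meets at most three syllables. Every relator needs at least eight pieces, and the presentation is $C(6)$.

For each $j$ and each sheet $i$, append to $\ell_j$ the loop that Lemma 6.2 provides for the corresponding $w_s$. Perturb the resulting loops to disjoint embedded circles $\ell_j'$ in $Z^+\setminus(\Sigma\cup C)$. They have trivial monodromy. By (F1), their lifts to $X_2[m]$ are isotopic to circles spelling exactly the words $R_s$.

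Now surger the circles $\ell_j'$, with any framings, and surger all their lifts. Each $\ell_j'$ still crosses its own base neck once and misses the others. By (F2), the new base is $Z$, by an identification that is the identity near $C$. We obtain a connected oriented cover $X\to Z$ branched along $\Sigma$.

By Lemma 4.3, $X[m]\in\mathcal C_m$. Moreover, $X[m]$ is obtained from $X_1[m]$ by connected sums and surgeries on circles. Since $A[m]$ embeds in $X_1[m]$, it embeds in $X[m]$ by Lemma 3.1.

It remains to check the homology class. The surface $B$ lies in a ball, and $F$ is a boundary. Step 2 replaces $[B']$ by $2[B']$, and Step 3 adds trivial spheres. The self-sums and the surgeries that cancel them preserve $H_2$ of the base and these classes. Hence $[\Sigma]=0$. This proves Proposition 6.1. ∎

## 7. Proof of Theorem A

Fix $g\geq g_0$, and take $\Sigma$ and $X\to Z$ from Proposition 6.1. For each prime $m$, compose Freedman's homeomorphism $D\to D[m]$ with a diffeomorphism $D[m]\to D$ that is the identity near the boundary. Extend by the identity to a homeomorphism $h_m$ of $Z$, and put
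$$\Sigma_m=h_m(\Sigma).$$

The map $h_m$ is a smooth embedding on $Z\setminus C$, so $\Sigma_m$ is a smooth surface. By the Alexander trick, $h_m$ is topologically isotopic to the identity by an isotopy supported in $D$. This proves the first assertion of the theorem.

The pair $(Z,\Sigma_m)$ is diffeomorphic to $(Z[m],\Sigma)$. Hence $X[m]$ is a cover of $Z$ branched along $\Sigma_m$, of a degree $d$ independent of $m$.

Suppose $X[n]$ and $X[m]$ are diffeomorphic as oriented manifolds, with $n$ and $m$ prime. Then $A[n]$ embeds in $X[m]\in\mathcal C_m$, so $n=m$ by Proposition 3.3.

The complement of a closed smooth surface in $Z$ has finitely generated fundamental group. So the surface has only finitely many connected branched covers of degree $d$, and each has at most two orientations. Every diffeomorphism class of pairs therefore contains $(Z,\Sigma_m)$ for only finitely many primes $m$. Passing to an infinite subsequence proves the second assertion. ∎

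## References

[AKMR] D. Auckly, H. J. Kim, P. Melvin, D. Ruberman, *Stable isotopy in four dimensions*, J. London Math. Soc. 91 (2015).

[CD] R. Charney, M. Davis, *Strict hyperbolization*, Topology 34 (1995).

[CT] J. Corson, B. Trace, *Diagrammatically reducible complexes and Haken manifolds*, J. Austral. Math. Soc. 69 (2000).

[DHHRS] M. Davis, K. Hayden, J. Huang, D. Ruberman, N. Sunukjian, *Exotic aspherical 4-manifolds*, preprint (2024).

[DJ] M. Davis, T. Januszkiewicz, *Hyperbolization of polyhedra*, J. Differential Geom. 34 (1991).

[FKV] S. Finashin, M. Kreck, O. Viro, *Exotic knottings of surfaces in the 4-sphere*, Bull. Amer. Math. Soc. 17 (1987).

[Fr] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[FS1] R. Fintushel, R. Stern, *Surfaces in 4-manifolds*, Math. Res. Lett. 4 (1997).

[FS2] R. Fintushel, R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).

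[Ga] D. Galvin, *The Casson–Sullivan invariant for homeomorphisms of 4-manifolds*, preprint (2024).

[Ge] S. Gersten, *Reducible diagrams and equations over groups*, in Essays in Group Theory, Springer (1987).

[G1] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[G2] R. Gompf, *Infinite order corks*, Geom. Topol. 21 (2017).

[G3] R. Gompf, *Minimal genera of open 4-manifolds*, Geom. Topol. 21 (2017).

[GS] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc. (1999).

[Ha] K. Hayden, *Exotically knotted disks and complex curves*, arXiv:2003.13681.

[HS] N. Hoffman, N. Sunukjian, *Null-homologous exotic surfaces in 4-manifolds*, Algebr. Geom. Topol. 20 (2020).

[IP] M. Iori, R. Piergallini, *4-manifolds as covers of the 4-sphere branched over non-singular surfaces*, Geom. Topol. 6 (2002).

[JMZ] A. Juhász, M. Miller, I. Zemke, *Transverse invariants and exotic surfaces in the 4-ball*, Geom. Topol. 25 (2021).

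[K] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[Mi] J. Miyazawa, *A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots*, arXiv:2312.02041.

[N] *Non-smoothable surfaces in the 4-sphere*, arXiv:2603.22202.

[NS] P. Naylor, H. Schwartz, *Gluck twisting roll spun knots*, Algebr. Geom. Topol. 22 (2022).

[O] OpenAI, *A smoothly knotted two-sphere with infinite cyclic knot group*, preprint (2026), as cited in arXiv:2607.15062.

[T] C. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994); *More constraints on symplectic forms from Seiberg–Witten invariants*, Math. Res. Lett. 2 (1995).

[Y] K. Yasui, *Corks, exotic 4-manifolds and genus functions*, arXiv:2501.18584.
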